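# Site disorder and the superfluid region of the two-dimensional Bose-Hubbard model: rigorous results

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum Monte Carlo simulations indicate that site disorder enlarges the superfluid region of the two-dimensional Bose-Hubbard model. We prove theorems of this kind in the thermodynamic limit. For the quantum rotor form of the model, no realization of the disorder can lower the phase correlations, the stiffness or the Matsubara conductivity below their values in the clean particle-hole symmetric system. The critical coupling therefore never exceeds its clean value. For the full Bose-Hubbard model with uniform disorder of width $\Delta$, the ground state is condensed whenever $t\ge CU$ and $\mu\ge-\Delta/20$, with $C$ independent of $\Delta$. Moreover, every point with $t>0$ of every Mott lobe is made condensed by an arbitrarily small concentration of sufficiently strong symmetric impurities. Strong uniform disorder does the same if any diagonal hopping is present.

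## I. INTRODUCTION

Ever since Fisher *et al.* [1] described the phases of disordered bosons, simulations have pointed to a surprising effect: a random potential, which localizes single particles, can turn an insulator into a superfluid [2–4]. The standard setting is the Bose-Hubbard (BH) Hamiltonian on the $L\times L$ square lattice,

$$H=-t\sum_{\langle uv\rangle}(a_u^\dagger a_v+{\rm H.c.})+\frac U2\sum_u n_u(n_u-1)+\sum_u(\epsilon_u-\mu)n_u .\tag{1}$$

Here $t,U>0$, the boundary conditions are periodic, and $L$ is even. The $\epsilon_u$ are independent and, unless stated otherwise, uniform on $[-\Delta,\Delta]$. We call the grand canonical ground state *condensed* if

$$n_0=\liminf_{L\to\infty}L^{-4}\sum_{u,v}\big[\langle a_u^\dagger a_v\rangle\big]>0,\tag{2}$$

where $[\,\cdot\,]$ is the disorder average.

When amplitude fluctuations are neglected, Eq. (1) is replaced by the quantum rotor model

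$$H_{\rm qr}=\frac U2\sum_u(\hat n_u-\nu_u)^2-J\sum_{\langle uv\rangle}\cos(\theta_u-\theta_v).\tag{3}$$

Here $\hat n_u=-i\partial/\partial\theta_u$, and $\nu_u=(\mu-\epsilon_u)/U$, with $\mu$ measured from the center of a Mott lobe. Its discrete-time Villain form is the link-current model [5].

The evidence for disorder-enhanced superfluidity in two dimensions is numerical. Krauth, Trivedi and Ceperley [2] observed the effect in small systems. Lin, Sørensen and Ceperley [3] found $4t_c/U=0.112(1)$ at $\mu/U=0.375$ and $\Delta=U$, against $0.2385$ without disorder. Söyler *et al.* [4] then mapped the phase diagram at unit filling. They found superfluidity up to $U/t=48$, against the clean value $16.74$, and up to $\Delta/t\approx70$. At the weakest disorder they could not resolve the shift of the transition, and they left its explanation for $d\ge2$ as an open problem.

Rigorous results have concerned other questions. The clean Mott lobes exist at small hopping [6]. Reflection positivity gives ground-state order for half-filled hard-core bosons [7] and for clean rotors at large $J/U$ [8], but a random potential destroys reflection positivity. The theorem of inclusions [9] addresses the transition out of the Mott phase and does not establish superfluidity.

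We prove two theorems. Theorem 1 fixes the direction of the effect in the rotor model for every strength and distribution of the disorder: the critical coupling cannot rise above its value at the clean lobe tip. Theorem 2 treats the full model (1). It bounds $t_c/U$ uniformly in $\Delta$, and it shows that suitable disorder of zero mean makes every point of every Mott lobe condensed, however small $t>0$ is. This includes the whole line $\mu/U=0.375$ studied in Ref. [3]. We do not sharpen the number $0.112(1)$, and we do not prove the strict inequality $t_c(U)<t_c(0)$ for the particular disorder $\Delta=U$ simulated there.

Two ideas are borrowed. Theorem 1 uses the doubling of variables due to Ginibre [10], which Miyao [11] applied to rotors without offsets. For Villain weights it amounts to an application of the lattice Gaussian inequality of Regev and Stephens-Davidowitz [12]. Theorem 2 averages over random routes before taking a second moment. This strategy comes from Refs. [13–15] and was recently used to prove condensation of the dilute three-dimensional hard-sphere gas [16]. Our insertion estimate differs from that work in needing no bound on local particle numbers, which is why it is uniform in the potential.

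Section II reduces condensation in the BH model to a one-body problem. Section III states and proves the two theorems.

## II. METHOD AND OVERLAP ESTIMATES

In this section the hoppings $t_{uv}=t_{vu}\ge0$ may include further bonds, and $V_u=\epsilon_u-\mu$. Let $E_0$ be the lowest energy over all particle numbers, and put $K=H-E_0\ge0$. The ground state in each number sector is unique and nonnegative, and the observable in Eq. (2) conserves particle number. It therefore suffices to treat a normalized nonnegative $N$-particle state $\Psi$ with $K\Psi=0$. For a real function $g$, write $a(g)=\sum_ug_ua_u$.

### A. Guided insertion of a boson

A *guide* on the time interval $[0,T]$ consists of:

- a piecewise constant set of sites $S(\tau)$;
- a bounded, piecewise continuous real matrix $M(\tau)$ on $S(\tau)$, with off-diagonal entries only where $t_{uv}>0$;
- a continuous unit vector $h(\tau)$, supported in $S(\tau)$, with $\dot h=Mh$.

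We require $M+M^{\rm T}\le0$ and, for all $f\ge0$ supported in $S(\tau)$,

$$Q(f)=\sum_{u\ne v}\frac{M_{uv}^2}{t_{uv}}f_uf_v+\sum_u(V_u+2M_{uu})f_u^2\le0 .\tag{4}$$

Guides can be concatenated. They can also be reversed by $M(\tau)\to M(T-\tau)^{\rm T}$, because constancy of $|h|$ forces $(M+M^{\rm T})h=0$.

**Lemma 1.** *Let $g,g'$ be nonnegative unit vectors. Draw a guide at random from a finite family with $h(0)=g$ and $h(T)=g'$. For two independent draws, let $O$ be the total time during which their sets $S^1(\tau)$ and $S^2(\tau)$ intersect. Then*

$$G=\langle\Psi|a(g')e^{-TK}a^\dagger(g)|\Psi\rangle\ \ge\ \frac1{\mathbb E\,e^{3UO}} .\tag{5}$$

*Proof.* By the Feynman-Kac formula, $G$ is the total mass of a positive measure on pairs $(X,j)$. Here $X=(x_0,\dots,x_N)$ is a set of labeled world lines and $j\in\{0,\dots,N\}$. The measure is

$$d\Omega=g_{x_0(0)}\Psi(X(0)\setminus0)\;\Big(\prod_{\rm jumps}t_{uv}\,d\tau\Big)\,e^{-\int_0^T(\mathcal V(X)-E_0)d\tau}\;g'_{x_j(T)}\Psi(X(T)\setminus j),$$

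where $\mathcal V$ is the diagonal part of $H$ and $X\setminus j$ omits line $j$.

A *marker* starts on line $0$ and ends on line $j$. It may switch between two lines whenever they occupy the same site, and its position $u(\tau)$ must remain in $S(\tau)$. For a given guide define

$$R(X,j)=\sum_{\rm markers}\int\Big(\prod_{\rm switches}U\,d\tau\Big)\prod_{\substack{\text{marker jumps}\\u\to v}}\frac{M_{vu}}{t_{uv}}\;\exp\int_0^T(V_u+M_{uu})\,d\tau .$$

This function may change sign. All sums below converge absolutely, since the lattice is finite and the coefficients are bounded.

*First moment.* Let $\chi_u(\tau)$ be the weight in $\int R\,d\Omega$ accumulated up to time $\tau$, with the marker at $u$. We regard it as a symmetric function of the $N$ unmarked positions.

The marked line contributes $-V_u-Un_u$ to $\dot\chi_u/\chi_u$, where $n_u$ counts unmarked lines. The factor $R$ cancels $V_u$. A switch leaves the unordered set of unmarked positions unchanged, so switches contribute $+Un_u$ and cancel the interaction. Hence

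$$\dot\chi_u=-K\chi_u+\sum_vM_{uv}\chi_v .$$

The solution is $\chi_u=h_u\Psi$, which gives

$$\int R\,d\Omega=1 .\tag{6}$$

*Second moment.* The integral $\int R^1R^2\,d\Omega$ contains two markers. Let $\phi_u$ be the accumulated weight when they are on the same line at $u$. It is an $N$-particle vector. Let $\sqrt N\,\psi_{uv}$ be the weight when they are on different lines at $u$ and $v$. It is an $(N-1)$-particle vector, and is absent if $N=0$. Both are averaged over orderings of the unmarked lines. They obey

$$\dot\psi_{uv}=-K\psi_{uv}+\sum_w\big(M^1_{uw}\psi_{wv}+M^2_{vw}\psi_{uw}\big)+U\delta_{uv}\,(2a_u\phi_u-\psi_{uu}),\tag{7}$$

$$\dot\phi_u=-(K+Un_u)\phi_u+(V_u+M^1_{uu}+M^2_{uu})\phi_u+\sum_{w\ne u}\frac{M^1_{uw}M^2_{uw}}{t_{uw}}\phi_w+2Ua_u^\dagger\psi_{uu}.\tag{8}$$

The terms arise as follows.

- On different lines, each marker cancels its interaction with the unmarked lines, as in the first moment. Only the interaction $-U\delta_{uv}$ between the two marked lines remains.
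- On a common line, the factors from $R^1$ and $R^2$ both act on that line. This gives the second and third terms of Eq. (8). The interaction $-Un_u$ is not canceled, because simultaneous switches have measure zero.
- Either marker may leave the common line. This adds $2UN\phi_u(\,\cdot\,,u)$ to the derivative of $\sqrt N\psi_{uu}$, which is the term $2Ua_u\phi_u$.
- Either marker may join the other. The freed line is inserted among the unmarked ones in a uniformly random slot, which gives $2Ua_u^\dagger\psi_{uu}$.

When $S^1$ or $S^2$ changes, components outside the new sets are discarded.

Put $\mathcal N=\sum\|\psi_{uv}\|^2+\sum\|\phi_u\|^2$ and $f_u=\|\phi_u\|$. We use $K\ge0$, $M^i+M^{i\,\rm T}\le0$ and $2|M^1_{uw}M^2_{uw}|\le(M^1_{uw})^2+(M^2_{uw})^2$. Then

$$\tfrac12\dot{\mathcal N}\le\tfrac12\big(Q^1(f)+Q^2(f)\big)+U\sum_{u\in S^1\cap S^2}\Big(4\|a_u\phi_u\|\,\|\psi_{uu}\|-\|a_u\phi_u\|^2-\|\psi_{uu}\|^2\Big).$$

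The first term is nonpositive by Eq. (4). Each term of the sum is at most $3\|\psi_{uu}\|^2$. Discarding components can only lower $\mathcal N$. Initially $\phi_u=g_u\Psi$ and $\psi=0$, so $\mathcal N(0)=1$. Both markers end on line $j$, and therefore

$$\int R^1R^2\,d\Omega=\sum_ug'_u\langle\Psi|\phi_u(T)\rangle\le\sqrt{\mathcal N(T)}\le e^{3UO}.$$

Finally, apply the Cauchy-Schwarz inequality to $\bar R=\mathbb E R$. By Eq. (6),

$$1=\Big(\int\bar R\,d\Omega\Big)^2\le G\int\bar R^2\,d\Omega\le G\,\mathbb E\,e^{3UO}.\qquad\square$$

### B. Elementary moves

Fix $D,B,\kappa>0$. Call a site $w$ a *well* if $V_w\le-D$, and let $e_w$ be the unit vector at $w$. A *dimer* is a vector $(e_u+e_v)/\sqrt2$ on a nearest-neighbor bond.

**Lemma 2.** *Guides exist for the following moves, and they use only the sites named.*

*(i) Between wells joined by a bond of hopping $t_*$, in time $\pi/2\kappa$, if $\kappa^2\le t_*D$.*

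*(ii) Between wells with a common nearest neighbor $z$ satisfying $V_z\le B$, in time $3\pi/2\kappa$, if $\kappa\le B$ and $8\kappa^2B\le t^2D$.*

*(iii) Between wells joined by a self-avoiding nearest-neighbor path of at most $k$ steps on which $V\le B$, in time at most $2k/\kappa$, if $D\ge D_0(k,B,\kappa,t)$.*

*(iv) Between dimers that share a site, in time $2/\kappa$, if $V\le t/2$ on the three sites and $\kappa\le t/2$.*

*A guide may also rest for any time on a well, or on a dimer with $V\le t/2$.*

*Proof.* In each case $M=A-P$, where $A$ is antisymmetric with $Ah=\dot h$, and $P\ge0$ with $Ph=0$. Only Eq. (4) needs checking. Note that $M_{uv}^2+M_{vu}^2=2(A_{uv}^2+P_{uv}^2)$.

(i) Rotate $e_w$ into $e_{w'}$ at angular speed $\kappa$, with $P=0$. Then $Q\le2\kappa^2f_wf_{w'}/t_*-D(f_w^2+f_{w'}^2)\le0$.

(ii) On $(w,z,w')$ take

$$h=(\cos\alpha\cos\vartheta,\ \sin\alpha,\ \cos\alpha\sin\vartheta),\qquad\tan^2\alpha_0=\kappa/B .$$

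Use three stages of duration $\pi/2\kappa$, each at constant angular speed. First raise $\alpha$ from $0$ to $\alpha_0$ at $\vartheta=0$. Then raise $\vartheta$ to $\pi/2$. Then lower $\alpha$ to $0$.

In the first and last stages, $A$ is a plane rotation with speed at most $\kappa$. In the middle stage, $A_{zw}=\kappa\cot\alpha_0\sin\vartheta$ and $A_{zw'}=-\kappa\cot\alpha_0\cos\vartheta$. Take $P=B(yy^{\rm T}+y'y'^{\rm T})$ with

$$y=\cos\vartheta\,e_z-\tan\alpha\,e_w,\qquad y'=\sin\vartheta\,e_z-\tan\alpha\,e_{w'} .$$

Then $P_{zz}=B$, and all off-diagonal entries of $A$ and $P$ have modulus at most $\sqrt{\kappa B}$. Thus

$$Q\le\frac{4\kappa B}{t}f_z(f_w+f_{w'})-Bf_z^2-D(f_w^2+f_{w'}^2),$$

which is nonpositive when $8\kappa^2B\le t^2D$.

(iii) Number the sites of the path $0,1,\dots$, starting at the first well. In stage $i$, take $h\propto(1,\dots,1,s)$ on sites $0,\dots,i$, with $s$ rising from $0$ to $1$ at rate $\kappa$. Direct differentiation shows that $Ah=\dot h$ holds for

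$$A_{l,l-1}=\frac{l s\kappa}{i+s^2}\quad(l<i),\qquad A_{i,i-1}=\frac{i\kappa}{i+s^2}.$$

These entries are at most $\kappa$. Take $P=\sum_{l=1}^i\gamma_l\,y_ly_l^{\rm T}$, with $y_l=e_l-e_{l-1}$ for $l<i$ and $y_i=e_i-se_{i-1}$. Choose

$$\gamma_{k+1}=0,\qquad\gamma_l=B+\kappa+4\gamma_{l+1}^3/t^2 .$$

Bond $l$ contributes to $Q$ at most

$$\frac{4\gamma_l^2}{t}f_{l-1}f_l\le\gamma_lf_l^2+\frac{4\gamma_l^3}{t^2}f_{l-1}^2 .$$

For $l\ge1$, the resulting coefficient of $f_l^2$ is at most $B-\gamma_l+4\gamma_{l+1}^3/t^2<0$. The coefficient of $f_0^2$ is nonpositive if $D\ge D_0:=\gamma_0$. After the last stage, $h$ is uniform on the path. We finish with the reverse of the same construction started from the other well.

(iv) Use stage $i=2$ of (iii) with $\gamma_1=\gamma_2=t$. The two bonds contribute at most

$$(t+\kappa^2/t)(f_0^2+f_1^2)+(ts^2+\kappa^2/t)(f_1^2+f_2^2).$$

The diagonal of $P$ is $(t,\,t+ts^2,\,t)$. Hence $Q\le(-t/2+2\kappa^2/t)|f|^2\le0$. Then reverse the same stage from the other dimer.

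To rest, take $M=0$ on a well, or $M=-t(e_u-e_v)(e_u-e_v)^{\rm T}$ on a dimer. $\square$

### C. Routes that seldom meet

Consider a square array of $m^n\times m^n$ cells, each declared good or bad. Level-$0$ blocks are cells. A level-$r$ block is an $m\times m$ array of level-$(r-1)$ sub-blocks, and it is good if at most one of them is bad. A cell is *sound* if it and all blocks containing it are good. A *walk* either stays put or moves to a nearest neighbor at each step. Distances are taken in the maximum norm.

**Lemma 3.** *There are absolute integers $m$ and $b$ with the following property. Any two sound cells are joined by a random walk of $b^n$ steps on good cells such that, for two independent copies $X$ and $X'$,*

$$\mathbb E\exp\Big(\frac1{2b}\,\#\{i<b^n:|X_i-X'_i|\le5\}\Big)\le e^3 .\tag{9}$$

*Proof.* Take $m\ge5$. Start at level $n$ with the one-step walk that stays on the whole array. Refine a walk $(X^r_i)$ on good level-$r$ blocks as follows.

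Choose independently a uniformly random good sub-block $Y_i$ of each $X^r_i$. At the two ends, choose instead the sub-blocks containing the prescribed cells. Join $Y_i$ to $Y_{i+1}$ by an ideal route of $3m$ steps that moves horizontally, then vertically, and then waits. This route lies in the rectangle $X^r_i\cup X^r_{i+1}$.

The rectangle contains at most one bad sub-block in each parent. These cannot cut off a corner, and they can be bypassed through the sub-blocks surrounding them. Replace each bad position of the ideal route by an adjacent good one. Then join successive positions by good walks of exactly $c_1$ steps inside the rectangle, where $c_1$ does not depend on $m$. This gives $b=3mc_1$ steps, always within distance $c_1+1$ of the current ideal position.

Suppose that $Y_i$ and $Y_{i+1}$ were uniform on all sub-blocks. At a fixed time, the ideal route would be at a given sub-block with probability at most $2/m^2$ while moving horizontally. The bounds are $2/m^2$ while moving vertically and $1/m^2$ while waiting. Restricting to good sub-blocks changes these bounds by less than a factor of $2$.

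Let $\xi_i$ count the times in the $i$th interval at which two independent refined walks are within distance $5$. Condition on the two level-$r$ walks. Except in the first and last intervals,

$$\mathbb E\,\xi_i\le b\cdot\frac{10(2c_1+13)^2}{m^2}\le\frac14,$$

once $m$ is fixed large enough. Also $\xi_i=0$ unless $|X^r_i-X'^r_i|\le5$, because sub-blocks within distance $5$ have parents within distance $1$.

Let $\mathcal E_r$ be the count in Eq. (9) at level $r$. For $\lambda\le1/2b$ we have $e^{2\lambda\xi_i}\le1+4\lambda\xi_i$, since $\xi_i\le b$. The $\xi_i$ with even $i$ are conditionally independent, and so are those with odd $i$. The Cauchy-Schwarz inequality therefore gives

$$\mathbb E\big(e^{\lambda\mathcal E_{r-1}}\,\big|\,\text{level }r\big)\le\exp\big(\tfrac12\lambda\mathcal E_r+2\lambda b\big).$$

Iterating, with $\mathcal E_n=1$, gives $\mathbb E\,e^{\lambda\mathcal E_0}\le e^{4\lambda b+\lambda}\le e^3$. $\square$

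### D. A one-body criterion for condensation

Fix the time step

$$T_0=\frac1{6bU},$$

and for an integer $\ell$ let $\Lambda_z=\ell z+[-\ell,\ell]^2$, $z\in\mathbb Z^2$, be overlapping cells.

**Proposition 4.** *There are absolute constants $\eta,c>0$ with the following property. Suppose that each cell is declared good or bad according to the disorder inside it, and is bad with probability at most $\eta$. Suppose that each good cell carries a nonnegative unit vector $h_z$ supported in it. Suppose also that for equal or adjacent good cells there is a guide of duration $T_0$ from $h_z$ to $h_{z'}$ inside $\Lambda_z\cup\Lambda_{z'}$. Then $n_0\ge c\,\ell^{-4}$.*

*Proof.* Take the largest array of $m^n\times m^n$ cells that fits in the lattice. Cells at distance at least $3$ are disjoint. By the Liggett-Schonmann-Stacey theorem [17], a finite-range dependent field with marginals close enough to one dominates an independent field of any prescribed density below one. So for small $\eta$ the good cells dominate an independent field with failure probability $\eta_0=1/4m^4$.

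For that field, the probability $\eta_r$ that a level-$r$ block is bad satisfies $\eta_r\le m^4\eta_{r-1}^2$. Hence $\eta_r\le4^{-r}\eta_0$, and each cell is sound with probability at least $1/2$.

Fix the disorder and two sound cells $z,z'$. Concatenate guides along the walk of Lemma 3. Two such guides can overlap during step $i$ only if $|X_i-X'_i|\le4$. Since $3UT_0=1/2b$, Lemmas 1 and 3 give

$$\langle a(h_{z'})e^{-TK}a^\dagger(h_z)\rangle\ge e^{-3},\qquad T=b^nT_0 .$$

Let $\mathcal S$ be the number of sound cells and $F=\sum_{z\ \rm sound}h_z$. Each site lies in at most nine cells, so $0\le F_u\le9$. Using $\langle a_u^\dagger a_v\rangle\ge0$ and $K\ge0$,

$$81\Big(L^2+\sum_{u,v}\langle a_u^\dagger a_v\rangle\Big)\ge\langle a(F)a^\dagger(F)\rangle\ge\langle a(F)e^{-TK}a^\dagger(F)\rangle\ge e^{-3}\mathcal S^2 .$$

Finally $[\mathcal S^2]\ge m^{4n}/4$, and $m^n\ge L/2m\ell$ for large $L$. $\square$

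## III. RESULTS

### A. Quantum rotors with arbitrary offsets

We allow any finite graph, any couplings $J_{uv}\ge0$, and any charging energy $\frac12(\hat n-\nu)\cdot\mathsf U(\hat n-\nu)$ with $\mathsf U$ positive definite. Long-range Coulomb interactions are thus included. A subscript on an expectation gives the offsets, with all other parameters held fixed.

**Theorem 1.** *For every real vector $\nu$ and every inverse temperature $\beta$,*

$$\langle\cos(\theta_u-\theta_v)\rangle_\nu\ge\langle\cos(\theta_u-\theta_v)\rangle_0 .\tag{10}$$

*On the periodic lattice, the winding number $W$ and the conductivity at each Matsubara frequency $\omega>0$ satisfy*

$$\langle W^2\rangle_\nu\ge\langle W^2\rangle_0,\qquad\sigma_\nu(i\omega)\ge\sigma_0(i\omega).\tag{11}$$

*The same holds in the link-current model.*

*Proof.* Discretize imaginary time with step $\delta$. The Trotter formula gives a sum over integer currents $j$ on the space-time links, with a product weight $w_\nu(j)$. A spatial link has the Bessel weight $I_j(\delta J_{uv})$. Each layer of temporal links has weight $\exp[-\frac\delta2(j-\nu)\cdot\mathsf U(j-\nu)]$. Put

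$$Z_\nu(\varrho)=\sum_{\nabla\cdot j=\varrho}w_\nu(j).$$

Let $\varrho$ be a unit source and sink at $u$ and $v$ in one time slice. Time reflection gives $Z_\nu(\varrho)=Z_\nu(-\varrho)$, and the left side of Eq. (10) is $Z_\nu(\varrho)/Z_\nu(0)$.

Take a current $j$ of the disordered system and a current $j'$ of the clean one, and set $p=j+j'$, $q=j-j'$. Define

$$\Gamma(p,q)=w_\nu\Big(\frac{p+q}2\Big)\,w_0\Big(\frac{p-q}2\Big)$$

when $p\equiv q$ modulo $2$ on every link, and $\Gamma=0$ otherwise. We claim that the kernel $\Gamma$ is positive semidefinite.

A temporal layer contributes

$$\mathbf 1_{p\equiv q}\;e^{-\frac\delta4(p-\nu)\cdot\mathsf U(p-\nu)}\;e^{-\frac\delta4(q-\nu)\cdot\mathsf U(q-\nu)},$$

which has rank one in each parity class. The same is true of a spatial link with Villain weight. A spatial link with Bessel weight contributes, with $x=\delta J_{uv}$,

$$\iint\frac{d\alpha\,d\alpha'}{(2\pi)^2}\,e^{x\cos(\alpha-\alpha')+x\cos(\alpha+\alpha')}e^{-ip\alpha+iq\alpha'}=\sum_{r\ge0}\frac{(2x)^r}{r!}c_r(p)c_r(q).$$

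Here $c_r(p)$ is the real $p$th Fourier coefficient of $\cos^r\alpha$. Every factor is positive semidefinite, so their tensor product $\Gamma$ is too.

Let $\mathbf 1_\varrho$ be the indicator of $\nabla\cdot p=\varrho$. Changing back to $j$ and $j'$ gives

$$(\mathbf 1_{\pm\varrho},\Gamma\mathbf 1_{\pm\varrho})=Z_\nu(\pm\varrho)Z_0(0),\qquad(\mathbf 1_\varrho,\Gamma\mathbf 1_{-\varrho})=Z_\nu(0)Z_0(\varrho).$$

The Cauchy-Schwarz inequality for $\Gamma$ yields

$$\frac{Z_\nu(\varrho)Z_\nu(-\varrho)}{Z_\nu(0)^2}\ge\frac{Z_0(\varrho)^2}{Z_0(0)^2},$$

which is Eq. (10).

If $X$ is a real linear function of the current, then $X(j)^2-X(j')^2=X(p)X(q)$. Therefore

$$Z_\nu(0)Z_0(0)\big(\langle X^2\rangle_\nu-\langle X^2\rangle_0\big)=(X\mathbf 1_0,\Gamma X\mathbf 1_0)\ge0 .$$

Each component of $W$ is such a function. The Kubo formula in current variables [5] reads

$$\sigma(i\omega)=\frac{2\pi\sigma_Q}{\beta L^2\omega}\Big\langle\Big|\sum_{u,\tau}j_x(u,\tau)e^{i\omega\tau}\Big|^2\Big\rangle,$$

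where $\sigma_Q$ is the conductance quantum. Taking $X$ to be the real and the imaginary part of the sum proves Eq. (11). All the inequalities survive the limit $\delta\to0$. $\square$

Equation (10) also survives the limit $\beta\to\infty$. Let $J_c(\mu,\Delta)$ be the smallest coupling above which the ground state of Eq. (3) has long-range order, defined as in Eq. (2) with $a_u$ replaced by $e^{-i\theta_u}$. The clean model at $\mu=0$ is ordered for large $J/U$ [8]. Hence

$$J_c(\mu,\Delta)\le J_c(0,0)<\infty\qquad\text{for all }\mu\text{ and }\Delta .\tag{12}$$

At $\mu=0$ the mean filling remains commensurate by symmetry. Equation (12) then says that the commensurate superfluid region with disorder contains the clean one. This includes arbitrarily weak disorder, where the simulations of the BH model in Ref. [4] could not resolve a shift. Integer offsets can be removed by a gauge transformation, so the inequalities cannot be strict for all $\nu$.

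### B. The Bose-Hubbard model at fixed chemical potential

Let $p_c$ be the site percolation threshold of the square lattice. We use three published facts.

- The threshold satisfies $0.556\le p_c<0.68$ [18].
- The matching lattice, in which diagonal sites are also neighbors, has threshold $1-p_c$ [19].
- On both lattices, connection probabilities decay exponentially below threshold [20].

**Theorem 2.** *There is an absolute constant $C$ such that the ground state of Eq. (1) is condensed in each of the following cases.*

*(a) The disorder is uniform with any width $\Delta\ge0$, and $\mu\ge-\Delta/20$ and $t\ge CU$. Here $n_0\ge1/C$.*

*(b) The disorder is uniform, a diagonal hopping $t'>0$ is added, and $\mu\ge-\Delta/20$ and $\Delta\min(t,t')\ge CU^2$.*

*(c) The parameters $t,U>0$ and $\mu$ are arbitrary, and the $\epsilon_u$ are independent and identically distributed with*

$$\Pr(\epsilon\le B_0)\ge p_0>p_c,\qquad\Pr(\epsilon\le-V_0)\ge q_0>0,$$

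*where $V_0$ exceeds a finite threshold depending only on $t,U,\mu,B_0,p_0,q_0$.*

*Proof.* We verify the hypotheses of Proposition 4. Put

$$k=2(2\ell+1)^2,\qquad\kappa=5k/T_0 .$$

Any chain of at most $k$ moves of types (i), (ii) and (iv) then takes less time than $T_0$, as does one move of type (iii). The guide rests for the remaining time. Once $\ell$ is fixed, $\kappa$ is a constant times $U$.

We will use circuits that lie in $\Lambda_z$ and surround its central square of side $4\ell/3$. Two such circuits in adjacent cells must cross, because their interiors overlap and neither fits inside the other.

*Case (a), with $\Delta<t/3$.* Every site has $V\le21\Delta/20<t/2$. Take $\ell=1$, declare every cell good, and let $h_z$ be a dimer in $\Lambda_z$. Moves (iv) connect adjacent cells, provided $\kappa\le t/2$. This holds for $t\ge CU$.

*Case (a), with $\Delta\ge t/3$.* Take $D=\Delta/20$ and $B=2\Delta$. Every site has $V\le B$. A site is a well if $\epsilon\le-\Delta/10$, so wells have density at least $0.45$. The other sites have density at most $0.55<p_c$.

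Call a cell good if it contains a circuit of wells on the matching lattice. If it does not, a nearest-neighbor path of other sites crosses the annulus. This has probability exponentially small in $\ell$. Fix an absolute $\ell$ that makes it smaller than $\eta$, and let $h_z=e_w$ for a well $w$ on the circuit.

The chosen wells of adjacent good cells are joined, inside the union of the two cells, by at most $k$ horizontal, vertical or diagonal steps through wells. Use move (i) for the straight steps. For a diagonal step use move (ii) through either corner site. The required conditions are

$$\kappa^2\le t\Delta/20,\qquad\kappa\le2\Delta,\qquad320\,\kappa^2\le t^2 .$$

The disorder strength has dropped out of the last condition. All three hold for $t\ge CU$, since $\Delta\ge t/3$.

*Case (b).* Use the same wells and circuits. Every step is now along a bond, so move (i) suffices. It requires only $\kappa^2\le\min(t,t')\Delta/20$.

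*Case (c).* Call a site passable if $\epsilon\le B_0$, and take $B=|B_0-\mu|+U$. Take $V_0>|B_0|+|\mu|$ and $D=V_0+\mu$. Sites with $\epsilon\le-V_0$ are then passable wells. Call a cell good if it contains a nearest-neighbor circuit of passable sites with a well on it, and let $h_z$ sit on that well.

The impassable sites have density below $1-p_c$. A passable circuit therefore exists except with probability exponentially small in $\ell$. Given the set of passable sites, each is a well independently with probability at least $q_0$. A circuit chosen from that set contains no well with probability at most $(1-q_0)^\ell$. Fix $\ell=\ell(p_0,q_0)$ so that a cell is bad with probability at most $\eta$.

The chosen wells of adjacent good cells are joined by a self-avoiding passable path of at most $k$ steps. Move (iii) applies as soon as $V_0+\mu\ge D_0(k,B,\kappa,t)$. $\square$

Part (a) applies to exactly the Hamiltonian and disorder distribution of Ref. [3], including the three chemical potentials simulated there. If $t_c$ denotes the hopping above which the ground state is condensed, it gives

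$$\sup_{\Delta\ge0}\ t_c(\mu,\Delta)\le CU\qquad(\mu\ge0).\tag{13}$$

At fixed $\mu\ge0$ and $t\ge CU$, no amount of disorder destroys the condensate. This contrasts with unit filling, where the simulations find an insulator at large $\Delta$ [4]. Part (a) also gives a strict enlargement of the condensed region. The clean ground state is the vacuum for $\mu<-4t$, whereas the disordered one is condensed down to $\mu=-\Delta/20$.

Parts (b) and (c) reach into the Mott lobes. By (b), any diagonal hopping allows strong uniform disorder to make every point with $t>0$ and $\mu\ge0$ condensed.

For an example of (c), start with uniform disorder of any fixed width, such as $0$ or $U$. Independently at each site, replace $\epsilon_u$ by $+V_0$ or by $-V_0$, each with probability $q_0\le1/4$. The distribution is bounded and symmetric, and we may take $p_0=3/4>p_c$. For every $t>0$, every $\mu$ and every $q_0>0$, the ground state is condensed once $V_0$ is large. This includes the small hoppings at which the clean system is proved to be a Mott insulator [6]. Along $\mu/U=0.375$, symmetric site disorder can therefore produce a condensate at any prescribed $t>0$.

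## IV. CONCLUSION

Disorder-enhanced superfluidity in two dimensions was known from simulations at selected parameters. For quantum rotors we have shown that disorder never lowers phase coherence below that of the clean lobe tip, at any size, temperature or disorder strength. For the full BH model we have bounded the critical hopping uniformly in the width of uniform disorder. We have also shown that disorder of zero mean can make every point of every Mott lobe condensed.

Three limits should be kept in mind. Theorem 2 is grand canonical, and strong disorder raises the mean density by filling the wells. It establishes a condensate, whereas the simulations measure the stiffness. Its constant $C$ is far too large to compete with a Monte Carlo estimate. A proof of the strict shift of $t_c$ at unit filling, for uniform disorder and nearest-neighbor hopping alone, remains open.
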